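\documentclass[a4paper,11pt,leqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\HH}{\mathbb H}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\inte}{\operatorname{int}}
\newcommand{\lk}{\operatorname{lk}}
\newcommand{\Top}{\mathrm{Top}}

\begin{document}

\title{Branched covers of topological manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every closed oriented topological manifold is a branched cover of the sphere. This extends Alexander's theorem to manifolds which cannot be triangulated. The main step is an extension theorem for branched covers under a lower bound for the local degree.
\end{abstract}

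\maketitle

\section{Introduction}

A continuous mapping between $n$-manifolds is a \emph{branched cover} if it is open and its fibers are discrete. Non-constant quasiregular mappings are the main analytic examples; see \cite{Ri}. Injective mappings given on the two sides of a spherical shell are joined by means of the annulus theorem of Kirby \cite{Ki}, or of Sullivan \cite{Su} in the quasiconformal category. Once injectivity is given up, the degree enters the problem. Pankka and Rajala \cite{PR} showed that an excess of degree inside the shell cannot be absorbed even by a quasiconformal frame, unless the frame is far from being closed. In the positive direction, extension theorems for branched covers were proved by Berstein and Edmonds \cite{BE} and by Heinonen and Rickman \cite{HR} in dimension three, by Piergallini and Zuddas \cite{PZ} in dimension four, and by Pankka and Wu \cite{PW} in all dimensions. These theorems concern triangulated manifolds.

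The most basic problem of this kind is to join the charts of a manifold into a single branched cover of the sphere. It is the global form of the idea, developed in terms of frames by Heinonen and Sullivan \cite{HS}, that branched coordinates can stand in for a smooth structure. Alexander \cite{Al} solved the problem in 1920 for triangulated manifolds, and hence for all manifolds of dimension at most three. Piergallini and Zuddas \cite{PZ} solved it for topological $4$-manifolds, using the fact that these are smoothable away from one point. In higher dimensions the failure of smoothability cannot be confined to points. Moreover, by the work of Galewski and Stern \cite{GS}, Matumoto \cite{Mat}, and Manolescu \cite{Ma}, in every dimension $n\ge 6$ there are closed oriented manifolds which have no triangulation at all. To our knowledge the problem has remained open for these manifolds. Our main theorem settles it.

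\begin{thm}\label{thm:main}
Let $X$ be a closed, connected, and oriented topological $n$-manifold, $n\ge 2$. Then there exists a branched cover $G\colon X\to S^n$.

If $n\ge 5$, then $G$ can be chosen to be piecewise linear with respect to a PL structure on $X\setminus\Sigma$, where $\Sigma$ is a closed set homeomorphic to a polyhedron of dimension $n-4$.
\end{thm}

The dimension of $\Sigma$ cannot be lowered if the Kirby--Siebenmann class of $X$ is non-zero. Indeed, if $X\setminus\Sigma$ has a PL structure, then this class comes from the group $H^4(X,X\setminus\Sigma;\Z/2)\cong\check H_{n-4}(\Sigma;\Z/2)$. The mapping $G$ is locally quasiregular in $X\setminus\Sigma$, but we obtain no bound for its distortion near $\Sigma$. We leave open whether $G$ can be made quasiregular in Sullivan's quasiconformal structure on $X$.

We deduce Theorem \ref{thm:main} from an extension theorem, in which the degree is used in the direction opposite to \cite{PR}: enough of it guarantees an extension. In the statement, $Z\subset S^n$ is a great sphere of dimension $n-4$, and $i(x,f)$ is the local degree of $f$ at $x$.

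\begin{thm}\label{thm:ext}
Let $X$ be a closed, connected, and oriented topological $n$-manifold, $n\ge5$, and let $\Sigma\subset X$ be a closed set such that $W=X\setminus\Sigma$ has a smooth structure. Then there exists $d_0=d_0(W)$ with the following property. Let $f\colon X\to S^n$ be a continuous mapping with $f^{-1}(Z)=\Sigma$, and suppose that
\begin{itemize}
\item[(a)] there are continuous mappings $s_1,\dots,s_N\colon Z\to X$ such that $f^{-1}(z)=\{s_1(z),\dots,s_N(z)\}$ for every $z\in Z$, and
\item[(b)] $i(x,f)\ge d_0$ for every $x\in\Sigma$.
\end{itemize}
Then $f|\Sigma$ extends to a branched cover $G\colon X\to S^n$ which satisfies $G^{-1}(Z)=\Sigma$ and is piecewise linear in a PL structure on $W$.
\end{thm}

It is essential that $d_0$ does not depend on $f$. The folds of $f$ may become arbitrarily complicated towards $\Sigma$, and all of them have to be removed with finitely many sheets.

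Several classical ideas enter the proof. We turn negative simplices inside out as Alexander does, and cancel sheets of opposite sign as in Hopf's theory of the degree. The surgery in Section \ref{sec:strip} is a form of the equivariant surgery of Montesinos \cite{Mo}. Deformation of maps to branched covers goes back to Edmonds \cite{Ed}. The use of a large local degree along a singular set is in the spirit of \cite{HR,PZ,PW}.

After the preliminaries in Section \ref{sec:prel}, we find in Section \ref{sec:smooth} a polyhedron of codimension four whose complement is smoothable. In Section \ref{sec:deg} we construct mappings of large local degree along a set containing this polyhedron, and reduce Theorem \ref{thm:main} to Theorem \ref{thm:ext}. The latter is proved in the remaining sections. Negative simplices are cancelled in Section \ref{sec:cancel}, at the cost of adding infinitely many small handles to $W$. Section \ref{sec:strip} shows how a handle is removed, and Section \ref{sec:proof} completes the proof.

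\section{Preliminaries}\label{sec:prel}

Unless otherwise stated, $n\ge5$ and $X$ is a closed, connected, and oriented topological $n$-manifold with a fixed metric. The open $r$-neighborhood of $E\subset X$ is $\mathcal N(E,r)$. We write $\HH$ for the quaternions and regard $S^n$ as the unit sphere of $\R^{n-3}\times\HH$, with the chordal metric and with balls $B(y,t)$. We set
\[
Z=S^n\cap(\R^{n-3}\times\{0\}),\qquad V=S^n\setminus Z,\qquad \delta(y)=\dist(y,Z).
\]
Since $Z$ has codimension four, $B(z,t)\setminus Z$ is simply connected for all $z\in Z$ and $t>0$. A sense-preserving stereographic projection from a point of $Z$ identifies $V$ with an open subset of $\R^n$. The words affine, convex, and PL refer in $V$ to this identification. For general position, regular neighborhoods, and other standard facts of PL topology, see \cite{RS}.

\subsection{Topological degree}

The degree $\deg(y,f,U)$ is defined when $y\notin f(\partial U)$. It is locally constant in $y$, additive in $U$, and invariant under homotopies for which it stays defined; see \cite[I.4]{Ri}. If $x$ is isolated in its fiber, then $i(x,f)=\deg(f(x),f,U)$ for small neighborhoods $U$ of $x$.

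\begin{lem}\label{lem:add}
Let $B\subset\R^n$ be a closed ball, and let $a\colon B\to\R^{n-4}$ and $\mu_1,\mu_2\colon B\to\HH$ be continuous. If $(a,\mu_1)$ and $(a,\mu_2)$ have no zeros on $\partial B$, then
\[
\deg(0,(a,\mu_1\mu_2),B)=\deg(0,(a,\mu_1),B)+\deg(0,(a,\mu_2),B).
\]
\end{lem}

\begin{proof}
After a small perturbation, the mappings are smooth and $0$ is a regular value of $a$ and of $a|\partial B$. Then $Y=\partial B\cap a^{-1}(0)$ is a closed $3$-manifold. It has an orientation for which $\deg(0,(a,\mu),B)$ is the degree of $\mu/|\mu|\colon Y\to S^3$ whenever $\mu$ has no zeros on $Y$. The degree of mappings into the group $S^3$ is additive under pointwise multiplication.
\end{proof}

\subsection{Positive mappings}

A PL mapping between oriented PL $n$-manifolds is \emph{positive} if it is a sense-preserving embedding on each $n$-simplex of some triangulation. At interior points such a mapping has positive local degree, so it is a branched cover.

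Let $F\colon M\to V$ be positive and proper, where $M$ has no boundary, and choose triangulations in which $F$ is simplicial. Then $F$ is a finite covering over the complement of the $(n-2)$-skeleton. It wraps the link of an $(n-2)$-simplex $\tau$ some number $r(\tau)\ge1$ of times around the link of $F(\tau)$. Near an interior point of $\tau$, it is the product of the identity of $\R^{n-2}$ and an $r(\tau)$-fold winding of a disc. We call $F$ \emph{simple} if $r(\tau)\le2$ for all $\tau$.

\begin{lem}\label{lem:simple}
Let $F\colon M\to V$ be positive and proper, and let $E\subset M$ be a closed discrete set of points at which $F$ is a local homeomorphism. Then there is a proper, simple, positive mapping $F'\colon M\to V$ such that $F'=F$ on $E$ and $|F'-F|\le\delta(F)/2$.
\end{lem}

\begin{proof}
Take the triangulations so fine that $|y-y'|\le\delta(y)/2$ whenever $y$ and $y'$ lie in the star of one $(n-2)$-simplex of $V$. Suppose that $r(\tau)\ge3$. The star of $\tau$ is the join of $\partial\tau$ and the disc $\hat\tau*\lk\tau$, where $\hat\tau$ is the barycenter. Let $D_\tau$ be a concentric copy of this disc. If the discs $D_\tau$ are small, then the balls $\partial\tau*D_\tau$ have disjoint interiors and miss $E$.

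On $\partial\tau*D_\tau$, the mapping $F$ is the join of $F|\partial\tau$ and a winding $D_\tau\to F(D_\tau)$. Replace the winding by a positive mapping of discs which has the same boundary values and only branch points of local degree two, and take the join again. The resulting mapping $F'$ has local degree at most two outside the $(n-3)$-skeleton.
\end{proof}

\subsection{Fine triangulations}

\begin{lem}\label{lem:val}
For every smooth $n$-manifold $W$ there is a number $v$ with the following property. Given an open cover of $W$, there is a PL triangulation of $W$ in which every simplex lies in a member of the cover and every vertex belongs to at most $v$ simplices of dimension $n$.
\end{lem}

\begin{proof}
The manifold $W$ has a complete Riemannian metric of bounded geometry \cite{Gr}, and hence a triangulation of bounded valence \cite{At,BDG}. We fix one, split each $n$-simplex barycentrically into $n+1$ cubes, and give these the metric of the unit cube.

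Given the cover, choose a $1$-Lipschitz function $\lambda\colon W\to(0,1]$ such that each ball $B(x,\lambda(x))$ lies in one of its members. Take the maximal dyadic subcubes $q$ whose side length is at most $(4\sqrt n)^{-1}\min_q\lambda$. They form a Whitney decomposition of $W$: cubes which touch have comparable sizes, with a constant depending only on $n$. Triangulate it in the usual way, by coning off the faces in order of increasing dimension. The resulting valence is bounded in terms of $n$ and the valence of the fixed triangulation.
\end{proof}

\section{Smoothing outside a polyhedron}\label{sec:smooth}

We use two results from the topology of manifolds. The first is the smoothing theorem of Kirby and Siebenmann \cite[Essays IV and V]{KS}. Let $BO\to B\Top$ be the natural fibration, and let $X\to B\Top$ classify the stable tangent bundle of $X$. An open subset of $X$ has a smooth structure if this mapping lifts to $BO$ over it. Moreover, the fiber $\Top/O$ is $2$-connected.

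The second is the taming theorem in codimension three, which combines \cite{BS} with \cite{Mi,Br}; see also \cite[Chapter 5]{DV}. Let $K$ be a compact polyhedron with $\dim K\le n-3$. Let $e\colon K\to\R^n$ be a topological embedding which is $1$-LCC, that is, small loops in $\R^n\setminus e(K)$ contract in small subsets of $\R^n\setminus e(K)$. Then, for every $\varepsilon>0$, there is a homeomorphism $H$ of $\R^n$ such that $H$ moves points less than $\varepsilon$ and $H\circ e$ is PL.

A compact set $P\subset X$, equipped with the structure of a polyhedron, is \emph{tame} if every point of $P$ lies in a chart of $X$ whose restriction to $P$ is PL. If $\dim P\le n-3$, then the subpolyhedra of a tame polyhedron $P$ are $1$-LCC by general position.

\begin{prop}\label{prop:P}
There is a tame polyhedron $P\subset X$, which is a union of $(n-4)$-simplices, such that $X\setminus P$ has a smooth structure.
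\end{prop}

\begin{proof}
Choose charts $\phi_j\colon X_j\to\R^n$, $1\le j\le k$, which are onto and for which the sets $B_j=\phi_j^{-1}([-1,1]^n)$ cover $X$. We construct tame polyhedra $P_j$, each a union of $(n-4)$-simplices, together with a lift to $BO$ over $U_j\setminus P_j$, where $U_j$ is a neighborhood of $B_1\cup\dots\cup B_j$. We start with $P_0=U_0=\emptyset$, and in the end we take $P=P_k$.

Suppose that $P_{j-1}$ and $U_{j-1}$ are given. Apply the taming theorem, with $\varepsilon=1/2$, to the restriction of $\phi_j$ to a compact subpolyhedron of $P_{j-1}\cap X_j$ which contains $P_{j-1}\cap\phi_j^{-1}([-5,5]^n)$. We obtain new coordinates on $X_j$ which are PL on $P_{j-1}\cap[-4,4]^n$. The cube $Q=[-2,2]^n$ of these coordinates contains $B_j$ in its interior.

Let $A_0\subset U_{j-1}$ be a compact neighborhood of $B_1\cup\dots\cup B_{j-1}$. Triangulate $Q$ so that $P_{j-1}\cap Q$ is a subcomplex and every simplex meeting $A_0$ lies in $U_{j-1}$. Let $A$ be the union of $A_0$ and these simplices, and set
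\[
P_j=P_{j-1}\cup Q^{(n-4)},
\]
where $Q^{(n-4)}$ is the $(n-4)$-skeleton. This is a tame polyhedron, and $P_j\cap Q=Q^{(n-4)}$.

Let $J$ be the subcomplex of the barycentric subdivision of $Q$ spanned by the barycenters of the simplices of dimension at least $n-3$. Then $\dim J\le3$, and the pair $(Q\setminus P_j,(A\cap Q)\setminus P_j)$ deformation retracts onto $(J,A\cap J)$. Since $\Top/O$ is $2$-connected, the given lift over $(A\cap Q)\setminus P_j$ extends over $Q\setminus P_j$. Together with the given lift over $A\setminus P_j$, this defines a lift over $(A\cup Q)\setminus P_j$. We take $U_j=\inte(A\cup Q)$.
\end{proof}

\section{Local degree and proof of Theorem \ref{thm:main}}\label{sec:deg}

We now cover $P$ by spheres, each of which is mapped homeomorphically onto $Z$. Multiplication of quaternions then produces a large local degree along all of them at once.

\begin{prop}\label{prop:f}
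There is a closed set $\Sigma\subset X$, containing $P$ and homeomorphic to a polyhedron of dimension $n-4$, with the following property. For every $d\ge1$ there is a continuous mapping $f\colon X\to S^n$ such that $f^{-1}(Z)=\Sigma$, condition {\rm(a)} of Theorem \ref{thm:ext} holds, and $i(x,f)\ge d$ for all $x\in\Sigma$.
\end{prop}

\begin{proof}
Since $P$ is tame, it has a triangulation in which every simplex is an affine simplex in some chart of $X$. Pass to the barycentric subdivision, and denote its $(n-4)$-simplices by $\sigma_1,\dots,\sigma_N$. Label each vertex by the dimension of the simplex of which it is the barycenter. The labels define a simplicial mapping $b\colon P\to\Delta^{n-4}$ which is a homeomorphism on every $\sigma_j$. We identify $\Delta^{n-4}$ with a closed hemisphere of $Z$.

The open simplices $\inte\sigma_j$ have pairwise disjoint open neighborhoods $O_j$ in $X$ with $O_j\cap P=\inte\sigma_j$. Fix $j$, and take coordinates $(x,t,y)\in\R^{n-4}\times\R\times\R^3$ near $\sigma_j$ in which $\sigma_j\subset\{t=0,\,y=0\}$. Choose a continuous function $\theta\colon\sigma_j\to[0,\infty)$ which vanishes exactly on $\partial\sigma_j$ and is so small that the set
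\[
L_j=\{(x,t,0): x\in\sigma_j,\ 0\le t\le\theta(x)\}
\]
lies in the chart and in $O_j\cup\partial\sigma_j$. Let $S_j$ be the union of $\sigma_j$ and the graph of $\theta$. It is a sphere, and we extend $b|\sigma_j$ to a homeomorphism $S_j\to Z$, with inverse $s_j$.

The graphs meet $P$ and each other only along their boundaries. Hence $\Sigma=\bigcup_jS_j$ is homeomorphic to a polyhedron, and $b$ is well defined and continuous on it. We extend $b$ to a continuous mapping $X\to\R^{n-3}$.

In the coordinates above, let $\psi(x,t)$ be the signed distance to $S_j$ within $\{y=0\}$, negative inside $L_j$. Regard $y$ as an imaginary quaternion. Let $\chi\colon X\to[0,1]$ be continuous, compactly supported in the chart, and equal to $1$ near $L_j$. Define $\nu_j\colon X\to\HH$ by
\[
\nu_j=\chi\cdot(\psi(x,t)+y)+1-\chi.
\]
The function $\psi+y$ takes non-positive real values only on $L_j$. Therefore $\nu_j^{-1}(0)=S_j$.

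For a continuous $\mu\colon X\to\HH$ with $\mu^{-1}(0)\subset\Sigma$, set
\[
f_\mu=\frac{(b,\mu)}{|(b,\mu)|}\colon X\to S^n.
\]
Then $f_\mu^{-1}(z)=\mu^{-1}(0)\cap b^{-1}(z)$ for $z\in Z$. Let $p\in\Sigma$ and $z=b(p)$, and let $a$ be the composition of $b$ with the orthogonal projection onto $z^\perp\cong\R^{n-4}$. In the corresponding chart of $S^n$ at $z$, the mapping $f_\mu$ is, near $p$, a positive multiple of $(a,\mu)$.

The fiber of $f_{\nu_j}$ over $z\in Z$ is the single point $s_j(z)$. Thus $i(s_j(z),f_{\nu_j})=\deg f_{\nu_j}$ for all $z$. We compute this number at a point $p\in\inte\sigma_j$, near which $\nu_j=-t+y$. The homotopy $(a(x,ut,uy),-t+y)$, $0\le u\le1$, has no zeros near $p$ other than $p$, and for $u=0$ it is a local homeomorphism. Hence $\deg f_{\nu_j}=\pm1$. Replacing $\nu_j$ by its conjugate if necessary, we may assume that the sign is positive.

Finally, let $f=f_\mu$ with $\mu=(\nu_1\cdots\nu_N)^d$. Then $f^{-1}(Z)=\Sigma$ and (a) holds. By Lemma \ref{lem:add},
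\[
i(p,f)=d\cdot\#\{j: p\in S_j\}\ge d\qquad\text{for all }p\in\Sigma. \qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}, assuming Theorem \ref{thm:ext}]
For $n\le3$ the claim is Alexander's theorem, and for $n=4$ it is proved in \cite{PZ}. Let $n\ge5$, and let $\Sigma$ be as in Proposition \ref{prop:f}. The set $W=X\setminus\Sigma$ is open in $X\setminus P$, so it has a smooth structure. Apply Proposition \ref{prop:f} with $d=d_0(W)$, and then Theorem \ref{thm:ext}.
\end{proof}

\section{Cancellation of negative simplices}\label{sec:cancel}

Let $X$, $\Sigma$, and $W$ be as in Theorem \ref{thm:ext}, and let $v$ be given by Lemma \ref{lem:val}. We set
\[
m=n^2v,\qquad d_0=2m+n2^n+3^n+3,
\]
and fix a mapping $f$ satisfying (a) and (b).

There is a continuous increasing function $\omega\colon(0,\infty)\to(0,\infty)$, with $\omega(t)\to0$ as $t\to0$, such that
\begin{equation}\label{eq:omega}
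f^{-1}(\bar B(z,t))\subset\mathcal N(f^{-1}(z),\omega(t))\qquad\text{for all }z\in Z,\ t>0.
\end{equation}
Indeed, suppose that $x_k\to x$, $z_k\to z$, and $|f(x_k)-z_k|\to0$. Then $x=s_j(z)$ for some $j$, and hence $\dist(x_k,s_j(z_k))\to0$.

We call a countable family of non-empty sets $A_\alpha\subset W$ \emph{null} if it is finite or $\diam A_\alpha+\dist(A_\alpha,\Sigma)\to0$. A null family is locally finite in $W$.

\begin{prop}\label{prop:cancel}
There are a PL structure on $W$, a PL mapping $h\colon W\to V$, a countable family of pairwise disjoint PL $n$-balls $D_\alpha^+,D_\alpha^-\subset W$, and three-point sets $E_\alpha\subset W$, such that:
\begin{itemize}
\item[(i)] $h$ and $f|\Sigma$ together define a continuous mapping on $X$;
\item[(ii)] $h$ is positive on $W\setminus\bigcup_\alpha\inte D_\alpha^-$;
\item[(iii)] $h$ maps $D^+_\alpha$ and $D^-_\alpha$ homeomorphically onto the same ball, and it reverses the orientation on $D^-_\alpha$;
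\item[(iv)] $E_\alpha$ misses all the balls, $h$ is constant on $E_\alpha$, and $h$ is a local homeomorphism at the points of $E_\alpha$;
\item[(v)] the sets $D^+_\alpha\cup D^-_\alpha\cup E_\alpha$ form a null family.
\end{itemize}
\end{prop}

\begin{proof}
\emph{Step 1: a generic approximation.}
Let $\epsilon(y)=\omega(4\delta(y))$ for $y\in V$. Take a triangulation of $W$ as in Lemma \ref{lem:val}. Let $g$ be affine on its simplices, with values at the vertices which are close to those of $f$ and have algebraically independent coordinates. If the triangulation and the approximation are fine enough, then $g$ maps $W$ into $V$, and
\begin{gather}
|g-f|\le\delta(f)/2\quad\text{in }W,\label{eq:close}\\
|y-y'|<\delta(y)\quad\text{and}\quad\epsilon(y')\le\sqrt2\,\epsilon(y)\quad\text{for }y,y'\in g(\sigma),\label{eq:small}
\end{gather}
for every simplex $\sigma$. We put $g=f$ on $\Sigma$. By \eqref{eq:close}, $g$ is continuous on $X$, and the geodesic homotopy from $f$ to $g$ keeps $W$ off $Z$. Thus $i(x,g)\ge d_0$ on $\Sigma$. Moreover, \eqref{eq:omega} and \eqref{eq:close} give
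\begin{equation}\label{eq:omega2}
g^{-1}(B(z,t))\subset\mathcal N(f^{-1}(z),\omega(2t))\qquad\text{for }z\in Z,\ t>0.
\end{equation}

The mapping $g$ is injective on every $n$-simplex. We call the simplex positive or negative according to the sign of the Jacobian. We claim that
\begin{equation}\label{eq:gp}
\text{each $y\in V$ lies in $g(\partial\sigma)$ for at most $m$ simplices $\sigma$ of dimension $n$.}
\end{equation}
Among the $(n-1)$-simplices whose images contain $y$, take a maximal disjoint family. It has at most $n$ members, since $n+1$ generic hyperplanes have no common point. Each $\sigma$ in \eqref{eq:gp} contains one of the at most $n^2$ vertices of this family. This proves \eqref{eq:gp}.

\smallskip
\emph{Step 2: neighborhoods of large degree.}
For a negative simplex $\sigma$, choose $y_\sigma\in g(\sigma)$ and a point $z_\sigma\in Z$ nearest to $y_\sigma$. Set $B_\sigma=B(z_\sigma,2\delta(y_\sigma))$ and $\epsilon_\sigma=\epsilon(y_\sigma)$. By \eqref{eq:small} and \eqref{eq:omega2},
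\[
g(\sigma)\subset B_\sigma,\qquad g^{-1}(B_\sigma)\subset\mathcal N(f^{-1}(z_\sigma),\epsilon_\sigma).
\]
The set $f^{-1}(z_\sigma)$ has at most $N$ points. Hence there is an integer $l(\sigma)\in[0,N^2)$, the \emph{level} of $\sigma$, such that no distance between these points lies in $[r_\sigma,10r_\sigma)$, where $r_\sigma=10^{l(\sigma)}\epsilon_\sigma$.

Being closer than $r_\sigma$ is then an equivalence relation on $f^{-1}(z_\sigma)$. The $r_\sigma$-neighborhoods of the classes cover $g^{-1}(B_\sigma)$. They have diameters at most $3r_\sigma$ and mutual distances at least $8r_\sigma$. Let $U_\sigma$ be the one which contains $\sigma$. Since $g(\partial U_\sigma)$ misses the connected set $B_\sigma$,
\begin{equation}\label{eq:deg}
\deg(y,g,U_\sigma)=\deg(z_\sigma,g,U_\sigma)\ge d_0\qquad\text{for }y\in B_\sigma.
\end{equation}
The sets $U_\sigma\cap W$ form a null family, since the levels are bounded.

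Suppose that $y\in g(\sigma)\cap g(\sigma')$ and $l(\sigma')\le l(\sigma)$. By \eqref{eq:small}, $r_{\sigma'}\le2r_\sigma$, and so $\diam U_{\sigma'}<8r_\sigma$. Consequently,
\begin{equation}\label{eq:nest}
g^{-1}(y)\cap U_{\sigma'}\ \text{ is either contained in $U_\sigma$ or disjoint from it.}
\end{equation}

\smallskip
\emph{Step 3: positive partners.}
We enumerate the negative simplices of each level, and treat the finitely many levels in increasing order. For each negative $\sigma$ we choose the following objects.
\begin{itemize}
\item A cubical grid in $\R^n$, parallel to the coordinate axes, which shares no hyperplane with the grids chosen earlier. The intersections of $g(\sigma)$ with its closed cubes, when they have interior points, are the \emph{pieces} of $\sigma$. They are convex polytopes.
\item For each piece $H$, a \emph{partner} $H^+\subset U_\sigma$. It lies in the interior of a positive simplex, and $g(H^+)=H$.
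\item A \emph{triple} $E_\sigma\subset U_\sigma$ of interior points of positive simplices. They have a common image in $g(\sigma)$, which differs from the images of the earlier triples.
\end{itemize}
All partners and triples are required to be pairwise disjoint. They will form a locally finite family in $W$, since the sets $g(\sigma)$ form a locally finite family in $V$.

Suppose that the choices have been made for the simplices preceding $\sigma$, and let $y\in g(\sigma)$. Let $p$ be the number of positive simplices which have an interior point in $g^{-1}(y)\cap U_\sigma$. Let $q$ be the number of closed negative simplices which meet $g^{-1}(y)\cap U_\sigma$. Evaluating \eqref{eq:deg} at a generic point near $y$ and using \eqref{eq:gp}, we find
\[
p-q\ge d_0-2m.
\]

We estimate how many of these $p$ points lie in earlier partners. Suppose that one of them lies in the partner of a piece $H$ of $\sigma'$. Then $y\in H$, and by \eqref{eq:nest} the point of $\sigma'$ over $y$ lies in $U_\sigma$. So $\sigma'$ is one of the $q$ simplices. Only one piece of $\sigma'$ contains $y$, unless $y$ lies on a hyperplane of the grid of $\sigma'$. This exception occurs for at most $n$ simplices $\sigma'$, one for each coordinate direction, and then at most $2^n$ pieces contain $y$. Hence at most $q+n2^n$ of the $p$ points lie in earlier partners. At most three of them belong to a triple. Therefore at least
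\[
d_0-2m-n2^n-3=3^n
\]
of them are \emph{free}, that is, outside all partners and triples chosen so far.

We first choose $E_\sigma$ among the free points over a suitable point of $g(\sigma)$. The estimate remains valid after this choice, since there is still at most one triple over any point. Being free is an open condition. Hence every $y\in g(\sigma)$ has a neighborhood with $3^n$ lifts which consist of free points of $U_\sigma$ and lie in the interiors of distinct positive simplices. By compactness of $g(\sigma)$, we may choose the grid so fine that every piece has $3^n$ such lifts. A piece meets at most $3^n-1$ other pieces of $\sigma$. We can thus choose the partners one by one so that intersecting pieces are lifted to different simplices. These partners are pairwise disjoint, and the induction is complete.

\smallskip
\emph{Step 4: separating the negative pieces.}
Let $\alpha$ run over all pairs $(\sigma,H)$, where $H$ is a piece of $\sigma$, and put $E_\alpha=E_\sigma$. Choose a convex polytope $\hat H\subset V$ with $H\subset\inte\hat H$ and $\diam\hat H\le2\diam H$. Let $D^+_\alpha\supset H^+$ be its lift to the positive simplex containing $H^+$. If $\hat H$ is close enough to $H$, these lifts exist and lie in $U_\sigma$ and in the interiors of their simplices. They are also pairwise disjoint and miss the triples.

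Let $H^-=\sigma\cap g^{-1}(H)$, and let $D^-_\alpha\subset\inte H^-$ be the complement of an open collar of $\partial H^-$. We redefine $g$ on $H^-$ without changing it on $\partial H^-$. The closed collar is mapped by a PL homeomorphism onto the shell $\hat H\setminus\inte H$, and $D_\alpha^-$ is mapped by a PL homeomorphism onto $\hat H$.

The mapping $g|H^-$ reverses the orientation, and the shell lies on the other side of $\partial H$ from $H$. So the new mapping preserves the orientation on the collar. It folds along $\partial D^-_\alpha$, and hence reverses the orientation on $D^-_\alpha$. Doing this for all $\alpha$, we obtain $h$.

Properties (ii)--(iv) hold by construction. Property (i) holds because $|h-g|\le2\diam g(\sigma)$ on $\sigma$. Property (v) holds because $D^+_\alpha\cup D^-_\alpha\cup E_\alpha\subset U_\sigma$, and each $\sigma$ has finitely many pieces.
\end{proof}

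\section{Surgery on symmetric strips}\label{sec:strip}

In this section $S^1\subset\mathbb C$ is the boundary of a square which is symmetric under conjugation, and $D^{n-2}\subset\R^{n-2}\times\{0\}\subset\R^{n-1}$ is a cube centered at the origin. Let $F\colon M\to V$ be positive. A \emph{symmetric strip} for $F$ is a PL embedding $\Lambda\colon S^1\times D^{n-2}\to\inte M$ which extends to a PL embedding of $S^1\times\R^{n-1}$ and satisfies
\[
F(\Lambda(c,w))=F(\Lambda(\bar c,w))\qquad\text{for all }(c,w)\in S^1\times D^{n-2}.
\]
Its \emph{core} is the circle $\Lambda(S^1\times\{0\})$. A symmetric strip can be shrunk into any neighborhood of its core.

\begin{lem}\label{lem:surgery}
Let $Q$ be a PL $n$-ball, let $Q^*=Q\#(S^1\times S^{n-1})$, and let $C\subset Q^*$ be a circle of the form $S^1\times\{\mathrm{point}\}$. Suppose that a positive mapping $F\colon Q^*\to V$ has a symmetric strip with core $C$. Then there is a positive mapping $G\colon Q\to V$ such that $G=F$ on $\partial Q$ and $G(Q)=F(Q^*)$.
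\end{lem}

\begin{proof}
Cut $Q^*$ open along the strip. The result is PL homeomorphic to the complement of an open tubular neighborhood of $C$. Its new boundary component is $S^1\times S^{n-2}$, where $S^{n-2}$ is the double of $D^{n-2}$. On this component, the mapping induced by $F$ is invariant under $(c,w)\mapsto(\bar c,w)$. We identify the points that correspond under this involution, and call the quotient $Q'$.

An annulus with one boundary circle folded onto an interval is a disc. Thus a collar of $S^1\times S^{n-2}$ becomes $D^2\times S^{n-2}$, and $Q'$ is the PL manifold obtained from $Q^*$ by surgery on $C$ with some framing. The mapping $F$ descends to a PL mapping on $Q'$, which is unchanged on the $n$-simplices. The complement of the strip is connected, so this mapping is positive for one of the two orientations of $Q'$.

It remains to identify $Q'$. By the uniqueness of regular neighborhoods, we may take the tube around $C$ to be $S^1\times D_+$, where $D_+\subset S^{n-1}$ is a hemisphere. Every PL homeomorphism of $S^1\times D_+$ extends to $S^1\times S^{n-1}$ by reflection in the equator. Hence surgery on $C$ turns $S^1\times S^{n-1}$ into $S^n$, whatever the framing. Thus $Q'\cong Q\#S^n\cong Q$, relative to the boundary.
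\end{proof}

The next lemma shows that three sheets suffice to produce symmetric strips in every homotopy class.

\begin{lem}\label{lem:strip}
Let $F\colon M\to V$ be proper, simple, and positive, where $M$ has no boundary. Let $O\subset V$ be a simply connected domain, and let $\Omega$ be a component of $F^{-1}(O)$ which contains three points with the same image. Let $L\subset V$ be a closed subpolyhedron of dimension at most one. Then every loop $\gamma$ in $\Omega$ is freely homotopic in $\Omega$ to the core $C$ of a symmetric strip with $F(C)\cap L=\emptyset$.
\end{lem}

\begin{proof}
Triangulate so that $F$ is simplicial, and let $B$ be the part in $O$ of the $(n-2)$-skeleton of $V$. Fix $y_0\in O\setminus B$ and put $\Phi=\Omega\cap F^{-1}(y_0)$. The proper mapping $F\colon\Omega\to O$ has degree at least three, so $\#\Phi\ge3$.

A \emph{spoke} is a PL path $\beta$ in $O$ from $y_0$ to an interior point of an $(n-2)$-simplex, which meets $B$ only at its end. For $x\in\Phi$, let $\beta_x$ be its lift starting at $x$. Since $F$ is simple, at most two of these lifts end at any one point. If $x\ne x'$ and $\beta_x$, $\beta_{x'}$ have the same endpoint, we call the path $\beta_x\bar\beta_{x'}$ an \emph{edge} from $x$ to $x'$. Here the bar denotes the reversed path.

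Let $\beta^\circ$ be the loop in $O\setminus B$ which follows $\beta$ almost to its end, circles once around $B$, and returns. If an edge over $\beta$ starts at $x$, then the lift of $\beta^\circ$ from $x$ is homotopic in $\Omega$ to this edge. Otherwise the lift is a null-homotopic loop. Since $O$ is simply connected, the loops $\beta^\circ$ generate $\pi_1(O\setminus B,y_0)$. Paths in $\Omega$ can be pushed off $F^{-1}(B)$. It follows that every path in $\Omega$ with endpoints in $\Phi$ is homotopic to a product of edges. In particular, the graph formed by $\Phi$ and the edges is connected.

We now move two points of $\Omega$ so that they stay distinct and always have the same image. When they are at $x_1,x_2\in\Phi$, the following moves are available.
\begin{itemize}
\item[(1)] If an edge $e$ over $\beta$ leads from $x_1$ to a vertex other than $x_2$, the first point can follow $e$ while the second follows the null-homotopic loop $\beta_{x_2}\bar\beta_{x_2}$. The same holds with the roles exchanged.
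\item[(2)] If an edge $e$ over $\beta$ leads from $x_1$ to $x_2$, both points can follow their lifts of $\beta^\circ$. Up to homotopy, the first then traverses $e$ and the second traverses $\bar e$.
\end{itemize}

Since the graph is connected and has at least three vertices, some vertex $x_2$ has two distinct neighbors. Let $x_1$ be one of them, and represent the free homotopy class of $\gamma$ by a closed edge path based at $x_1$. Wherever this path runs through vertices $x,x_2,x$ in succession, we insert a detour from $x_2$ to a neighbor different from $x$, and back along the same edge. Then at every visit to $x_2$ the preceding and the following vertex are different.

Let the first point follow this path, while the second starts at $x_2$. Edges not incident to $x_2$ are traversed by move (1). Suppose that the path enters $x_2$ from $x$ along $e$, and leaves it for $x'\ne x$. We apply move (2) to $e$, which takes the second point to $x$ along $\bar e$. Move (1) then takes the first point on to $x'$, and another move (1) returns the second point to $x_2$ along $e$. In the end, the first point has described a loop freely homotopic to $\gamma$, and the second a null-homotopic loop.

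Let $\beta$ be the spoke of an edge joining $x_1$ and $x_2$. We precede the motion by $(\bar\beta_{x_1},\bar\beta_{x_2})$ and follow it by $(\beta_{x_1},\beta_{x_2})$. This gives paths $\gamma_1,\gamma_2\colon[0,1]\to\Omega$ with a common projection $\kappa$. They satisfy $\gamma_1(t)=\gamma_2(t)$ exactly for $t=0,1$, and the loop $\gamma_1\bar\gamma_2$ is freely homotopic to $\gamma$.

The path $\kappa$ meets $B$ at finitely many times, including $0$ and $1$, and only at interior points of $(n-2)$-simplices. We move these contact points within their simplices, and perturb $\kappa$ without creating new contacts, so that it becomes a PL arc missing $L$. We also arrange that near each contact $\kappa$ consists of radii of one transverse disc in the local product structure of $F$. The lifts follow the perturbation and keep the properties above. Now $C=\gamma_1\cup\gamma_2$ is an embedded circle.

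Thicken $\kappa$ to a thin, locally flat PL embedding $\psi\colon[0,1]\times D^{n-2}\to O$. Near each contact we take the product of $\kappa$ with a small disc in the $(n-2)$-simplex, and between the contacts we keep $\psi$ off $B$. The paths $\gamma_1$ and $\gamma_2$ extend uniquely to lifts of $\psi$. These lifts agree on $\{0,1\}\times D^{n-2}$ and are otherwise disjoint. Together they form an embedding $\Lambda$ of $S^1\times D^{n-2}$ with the required symmetry.

Near a contact, $\Lambda$ is the product of a disc and a broken line in a transverse disc. Thus $\Lambda$ is locally flat. It is two-sided because $M$ is orientable. After shrinking $D^{n-2}$, it therefore extends to $S^1\times\R^{n-1}$.
\end{proof}

\section{Proof of Theorem \ref{thm:ext}}\label{sec:proof}

Let $h$, $D^\pm_\alpha$, and $E_\alpha$ be as in Proposition \ref{prop:cancel}. By (a), $\Sigma$ is a finite union of $(n-4)$-spheres. So it is nowhere dense and separates no connected open subset of $X$. Since $X$ is compact, points of $W$ which are close in $X$ can be joined by paths in $W$ of small diameter.

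\smallskip
\emph{Adding handles.}
By (v), we can join $D^-_\alpha$ to $D^+_\alpha$ by PL arcs in $W$ which form a null family. We route these arcs around the balls they would otherwise cross, and make them disjoint by general position. Thin regular neighborhoods then give a null family of pairwise disjoint PL balls $Q_\alpha\subset W$ with $D^+_\alpha\cup D^-_\alpha\subset\inte Q_\alpha$.

Remove the interiors of all the balls $D^\pm_\alpha$, and glue $\partial D^-_\alpha$ to $\partial D^+_\alpha$ by identifying points with the same image under $h$. By (iii), the result is an oriented PL manifold $W^*$, in which each $Q_\alpha$ has been replaced by
\[
Q^*_\alpha\cong Q_\alpha\#(S^1\times S^{n-1}).
\]
Let $C_\alpha\subset Q^*_\alpha$ be a circle of the form $S^1\times\{\mathrm{point}\}$. By (ii), $h$ induces a positive mapping $F\colon W^*\to V$.

Choose a continuous mapping $\pi\colon W^*\to W$ which is the identity outside the interiors of the $Q^*_\alpha$ and maps $Q^*_\alpha$ into $Q_\alpha$. We call a family of subsets of $W^*$ null if its image under $\pi$ is null. By (i),
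\begin{equation}\label{eq:asym}
|F(x)-f(\pi(x))|\to0\qquad\text{as }\dist(\pi(x),\Sigma)\to0.
\end{equation}
In particular, $F$ is proper. By Lemma \ref{lem:simple}, applied with $E=\bigcup_\alpha E_\alpha$, we may assume that $F$ is simple. It still satisfies \eqref{eq:asym} and is constant on each $E_\alpha$.

\smallskip
\emph{Finding small symmetric strips.}
Join the points of $E_\alpha$ to $Q_\alpha$ by paths in $W$ which form a null family. Adding to these paths all the sets $Q^*_\beta$ for which they meet $Q_\beta$, we obtain a null family of compact connected sets $\Gamma_\alpha\subset W^*$ with $Q^*_\alpha\cup E_\alpha\subset\Gamma_\alpha$. By \eqref{eq:asym}, there are $z_\alpha\in Z$ and radii $t_\alpha\to0$ such that
\[
F(\Gamma_\alpha)\subset O_\alpha:=B(z_\alpha,t_\alpha)\setminus Z.
\]
Let $\Omega_\alpha$ be the component of $F^{-1}(O_\alpha)$ containing $\Gamma_\alpha$.

The sets $\Omega_\alpha$ form a null family. Indeed, by the properness of $F$ and \eqref{eq:asym}, we have $f(\pi(\Omega_\alpha))\subset\bar B(z_\alpha,t'_\alpha)$ with $t'_\alpha\to0$. By \eqref{eq:omega}, the connected set $\pi(\Omega_\alpha)$ is then covered by $N$ balls of radius $\omega(t'_\alpha)$ centered on $\Sigma$.

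Each $O_\alpha$ is simply connected, and $\Omega_\alpha$ contains $E_\alpha$. By Lemma \ref{lem:strip}, $C_\alpha$ is freely homotopic in $\Omega_\alpha$ to the core $C'_\alpha$ of a symmetric strip. We choose these cores successively, taking for $L$ the image under $F$ of all the circles $C_\beta$ and of the cores already chosen. Then all the circles $C_\alpha$ and $C'_\beta$ are pairwise disjoint.

\smallskip
\emph{Removing the handles.}
The homotopies from $C_\alpha$ to $C'_\alpha$ form a locally finite family of singular annuli. Since $n\ge5$, general position turns them into pairwise disjoint embedded annuli with the same boundaries. These have pairwise disjoint regular neighborhoods which form a null family. In each neighborhood, an ambient PL isotopy slides $C_\alpha$ across the annulus to $C'_\alpha$. Together the isotopies give a sense-preserving PL homeomorphism $\Psi$ of $W^*$ with $\Psi(C_\alpha)=C'_\alpha$ for all $\alpha$.

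The mapping $F\circ\Psi$ is positive and satisfies \eqref{eq:asym}. For each $\alpha$ it has a symmetric strip with core $C_\alpha$, which we shrink into the interior of $Q^*_\alpha$. Lemma \ref{lem:surgery} gives positive mappings $G_\alpha\colon Q_\alpha\to V$ such that $G_\alpha=F\circ\Psi$ on $\partial Q_\alpha$ and $G_\alpha(Q_\alpha)=F(\Psi(Q_\alpha^*))$. We define
\[
G=\begin{cases}
f&\text{on }\Sigma,\\
G_\alpha&\text{on }Q_\alpha,\\
F\circ\Psi&\text{on }W\setminus\bigcup_\alpha Q_\alpha.
\end{cases}
\]
Then $G|W$ is a positive mapping into $V$. Since the family $(Q_\alpha)$ is null, \eqref{eq:asym} shows that $G$ is continuous at the points of $\Sigma$.

The fibers of $G$ over $Z$ are those of $f$, so they are finite. A fiber over a point of $V$ is a compact discrete subset of $W$, so it is finite as well.

It remains to show that $G$ is open at a point $x\in\Sigma$. Let $U$ be an arbitrarily small neighborhood of $x$ with $G(x)\notin G(\partial U)$, and let $B$ be a ball about $G(x)$ which misses $G(\partial U)$. Since $W$ is dense, there is $x'\in U\cap W$ with $G(x')\in B$. All preimages of $G(x')$ lie in $W$ and have positive local degree. Therefore $\deg(G(x'),G,U)>0$. The degree is constant on $B$, and so $B\subset G(U)$. Thus $G$ is a branched cover. This completes the proof of Theorem \ref{thm:ext}, and with it the proof of Theorem \ref{thm:main}. \qed

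\end{document}
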